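\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\K}{{\bf K}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\Kr}{{\rm K}}
\newcommand{\Gr}{{\rm G}}
\newcommand{\TC}{{\rm TC}}
\newcommand{\THH}{{\rm THH}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Nrd}{{\rm Nrd}}
\newcommand{\Perf}{{\rm Perf}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\F}{{\mathcal F}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\XX}{{\mathfrak X}}
\newcommand{\oo}{{\mathfrak o}}
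\newcommand{\mm}{{\mathfrak m}}
\renewcommand{\O}{{\mathcal O}}
\renewcommand{\L}{{\mathcal L}}

\begin{document}

\title[Galois module classes of unramified covers]{The Galois module classes\\ of unramified covers over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary finite group $G$, we determine which elements of $\Cl(\Z[G])$ are Euler characteristics of coherent sheaves on $G$-torsors over projective $\Z$-schemes. For a $p$-group they are exactly the classes that lift to torsion elements of a certain abelian $p$-ramified Galois group. In general they are induced from the Sylow subgroups. We also extend the annihilation theorem of Pappas to all finite groups, with an annihilator bounded in terms of the dimension alone. The proofs use topological cyclic homology and the equivariant $\Kr$-theory of cones.
\end{abstract}
\maketitle

\centerline{\sc Contents}
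\noindent \S 1. Introduction\\
\S 2. Class groups\\
\S 3. A refined Euler characteristic\\
\S 4. Torsors over $\Z_p$\\
\S 5. Torsors over $\Z$\\
\S 6. Cones\\
\S 7. Compactifying and moving\\
\S 8. Galois module structure

\section{Introduction}

Let $G$ be a finite group and $\pi:X\to Y$ a $G$-torsor, with $Y$ projective and flat over $\Z$ of relative dimension $d$. Chinburg [C] attached to each $G$-equivariant coherent sheaf $\F$ on $X$ a class $\bar\chi^P(\F)$ in the finite group $\Cl(\Z[G])$. It vanishes exactly when ${\bf R}\Gamma(X,\F)$ can be represented by a bounded complex of finitely generated free $\Z[G]$-modules. Earlier work has concentrated on integers that annihilate these classes. In this paper we find the set of all such classes, for every $G$.

We first recall what is known. For $d=0$, Taylor's theorem on rings of integers [Ta] shows that $2\cdot\bar\chi^P(\F)=0$. Pappas treated $d=1$ in [P1] and arbitrary $d$ in [P2] (see also [P3]). For even $k\geq2$ let $e(k)$ be the absolute value of the numerator of $B_k/k$. For odd $k\geq3$ let $e(k)$ be the part of $\#\Kr_{2k-2}(\Z)$ supported at the primes for which Vandiver's conjecture fails. Write $G_p$ for a Sylow $p$-subgroup of $G$, and set
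$$
M_{d+1}(G)=\prod_{k=2}^{d+1}\prod_{p\mid e(k)}\#G_p .
$$
By [P2, Theorem 1.1], $M_{d+1}(G)\cdot\bar\chi^P(\F)$ lies in the kernel subgroup ${\rm D}(\Z[G])$, and it is killed by $\gcd(2,\#G)$ if all Sylow subgroups of $G$ are abelian. For $d=1$ and arbitrary $G$, Pappas [P4] later obtained an annihilator $2^a3^b$ whose exponents depend on $G$. That paper also restricts, in higher dimensions, the Adams eigenspaces in which the class can lie.

Let $\RR_d(G)\subset\Cl(\Z[G])$ be the set of classes $\bar\chi^P(\F)$ obtained from all $G$-torsors whose fibers over $\Z$ have dimension at most $d$. Taking disjoint unions shows that it is a subgroup. Set $\RR(G)=\bigcup_d\RR_d(G)$. This is a geometric analogue of McCulloh's group of realizable classes [Mc].

Suppose for the moment that $G$ is a $p$-group, and let $\phi$ be an irreducible character. Consider the maximal abelian pro-$p$ extension of $\Q(\phi)$ which is unramified at the finite primes not above $p$ and, unless $\phi$ is symplectic, split at the real places. Let $\XX_\phi$ be its Galois group, and let $\XX(G)$ be the product of the $\XX_\phi$, with one $\phi$ from each Galois orbit. Class field theory and the idelic description of the class group give a surjection
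$$
\XX(G)\longrightarrow\Cl(\Z[G])_p
$$
onto the $p$-primary part (see \S\ref{ideles}). We denote by $\Cl^\tau(\Z[G])$ the image of the {\sl torsion subgroup} of $\XX(G)$. Our main result is the following.

\begin{thm}\label{main1}
For every finite group $G$,
$$
\RR(G)=\bigoplus_{p\mid\#G}\Ind_{G_p}^G\Cl^\tau(\Z[G_p]).
$$
Every element of this group equals $\bar\chi^P(\O_X)$ for a $G$-torsor $X\to Y$ with $Y$ integral, projective and flat over $\Z$.
\end{thm}

In a fixed dimension we obtain an annihilator with no hypothesis on the Sylow subgroups. Set $\epsilon'(G)=2$ if $G_2$ has an irreducible symplectic character, and $\epsilon'(G)=1$ otherwise. Set
$$
m_{d+1}(G)=\prod_{k=2}^{d+1}\gcd(e(k),\#G).
$$

\begin{thm}\label{main2}
For every finite group $G$ and every $d\geq0$, the group $m_{d+1}(G)\cdot\RR_d(G)$ is contained in ${\rm D}(\Z[G])$ and is killed by $\epsilon'(G)$.
\end{thm}

Since $m_{d+1}(G)$ divides $M_{d+1}(G)$, this contains [P2, Theorem 1.1]. It also shows that the single integer $2\,e(2)\cdots e(d+1)$ kills $\RR_d(G)$ for all $G$. The next statements hold with no restriction on the dimension. Part (a) removes the factor $C_{d+1}(G)$ from [P2, Theorem 1.2].

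\begin{cor}\label{cor}
a) If the odd primes dividing $\#G$ satisfy Vandiver's conjecture, then $\RR(G)\subset{\rm D}(\Z[G])$. If they are regular, then $\epsilon'(G)\cdot\RR(G)=0$.

b) If $G$ is a $2$-group, then $\RR(G)$ is generated by the images of the complex conjugations in the groups $\XX_\phi$ with $\phi$ symplectic.

c) If $p$ is odd, then $\RR(\Z/p)=0$ if and only if $p$ satisfies Vandiver's conjecture.

d) If $p$ divides $B_k$, with $k$ even and $2\leq k\leq p-3$, then $\RR(\Z/p\times\Z/p)$ has rank at least $p-k$.
\end{cor}

For example, $\RR(\Z/37)=0$, while $\RR(\Z/37\times\Z/37)$ has rank at least $5$. Thus $\RR(G)$ is not in general generated by the classes of cyclic covers. The torsors that we construct have large dimension. We do not determine the individual groups $\RR_d(G)$, and we do not claim that the annihilator in Theorem \ref{main2} is the smallest possible.

The two inclusions in Theorem \ref{main1} have quite different proofs. For the upper bound, we lift $\bar\chi^P(\F)$ to a secondary invariant. It is modeled on the index of flat bundles of Atiyah, Patodi and Singer [APS] and on Greenlees's local cohomology theorem [Gr]. Descent for topological cyclic homology shows that over $\Z_p$ this invariant takes only the values that already occur in relative dimension zero. Global class field theory then forces the value at $p$ to be zero. This step has the role that the group logarithm has in [Ta]. The dimension enters through a filtration of the character ring, which replaces the cubic structures of [P2].

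For the lower bound, we construct over $\Z[1/p]$ a cone on which $G$ acts freely away from the vertex, together with a perfect complex supported at the vertex. The class of this complex on the vertex is divisible by a high power of $p$, yet it has an intersection number prime to $p$. The use of the localization sequence for this purpose follows Roberts and Srinivas [RS]. The Godeaux--Serre construction [Se] and Tougeron's implicit function theorem [To] then place an \'etale neighborhood of the vertex in a projective scheme whose non-free locus is finite over $\Z$. Finally we move the relevant classes off that locus.

In \S\ref{class} we reduce to $p$-groups. The refined invariant is defined in \S\ref{refined} and studied locally in \S\ref{local} and globally in \S\ref{global}. The constructions occupy \S\ref{cones} and \S\ref{moving}, which are independent of \S\S\ref{refined}--\ref{global}. The results above are deduced in \S\ref{final}.

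\section{Class groups}\label{class}

\subsection{}\label{devissage}
We identify equivariant sheaves on $X$ with sheaves on $Y$. The complex ${\bf R}\Gamma(X,\pi^*\F)$ is perfect over the group ring whenever $Y$ is projective over a regular Noetherian ring [P2, \S 11]. Over $\Z$ we obtain a homomorphism $\bar\chi^P:\Gr_0(Y)\to\Cl(\Z[G])$ of $\Gr_0(\Z[G])$-modules, so $\RR(G)$ is a $\Gr_0(\Z[G])$-submodule.

The group $\Gr_0(Y)$ is generated by the structure sheaves of integral subschemes. Those which are not flat over $\Z$ contribute zero ([Na]; see [P2, \S 11]). Hence flatness may be dropped from the definition of $\RR(G)$. Since $\RR(G)$ is finite, each of its elements equals $\bar\chi^P(\O_X)$ for some $Y$ that is a disjoint union of integral flat schemes.

\begin{lemma}\label{sylow}
The group $\RR_d(G_p)$ is a $p$-group, and $\RR_d(G)=\bigoplus_p\Ind_{G_p}^G\RR_d(G_p)$.
\end{lemma}

\begin{proof}
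Inducing torsors shows that $\Ind\,\RR_d(G_p)\subset\RR_d(G)$. Conversely, let $X\to Y$ be a $G$-torsor and $q:X/G_p\to Y$ the projection. Then $\bar\chi^P\circ q_*=\Ind\circ\bar\chi^P$. The map $q_*q^*$ is multiplication by $[q_*\O]$, which is the sum of $[G:G_p]$ and a nilpotent element of $\Kr_0(Y)$. Hence $q_*$ is surjective on $\Gr_0\otimes\Z_{(p)}$, and the $p$-part of $\RR_d(G)$ lies in $\Ind\,\RR_d(G_p)$. Applying this to $G_p$ and the primes other than $p$ gives the first assertion.
\end{proof}

{\sl From now until \S\ref{final}, $G$ is a $p$-group of order $n>1$, and $\Lambda=\Z[G]$.}

\subsection{}\label{ideles}
Let $C=\prod\Q(\phi)$ be the center of $\Q[G]$ and $J$ its group of finite ideles. Let $C^+\subset C^*$ be the subgroup of elements that are totally positive in the symplectic factors. The reduced norm identifies $\Kr_1(\Q[G])$ with $C^+$, and
$$
\Cl(\Lambda)=J\Big/C^+\prod_\ell\Nrd(\Z_\ell[G]^*)
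$$
(see [F, Ch.~I]). The factors with $\ell\neq p$ form the group $U^p$ of unit ideles whose component at $p$ is $1$. By class field theory, $\XX(G)$ is the maximal pro-$p$ quotient of $J/\overline{C^+U^p}$. This gives the surjection of the introduction.

Let $R_G$ be the character ring of $G$ and $I_G$ its ideal of virtual characters of degree zero. As in [F], we regard elements of $C^*$ and of $J$ as Galois equivariant homomorphisms on $R_G$.

\begin{lemma}\label{module}
Let $N>1$ be a power of $p$, and let $t\in\Cl(\Lambda)$ be the image of an element of $\XX(G)$ killed by $N$. For every $m\geq1$ there are a locally free left ideal $P\subset\Lambda$ of class $t$ and index prime to $p$, and an isomorphism $\alpha:P^N\to\Lambda^N$ congruent to the inclusion modulo $p^m$.
\end{lemma}

\begin{proof}
Let ${\mathcal K}\subset{\rm GL}_N(\widehat\Z[G])$ be the principal congruence subgroup of level $p^m$. The $p$-part of the finite group $J/C^+\Nrd({\mathcal K})$ is a quotient of $\XX(G)$. By weak approximation, we can represent the image of our element by $\Nrd(a)$, where $a$ is a finite idele of $\Q[G]$ with $a_p=1$ and $a_\ell\in\Z_\ell[G]$ for all $\ell$. Put $P=\widehat\Z[G]a\cap\Q[G]$.

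The matrix $a\cdot1_N$ has reduced norm in $C^+\Nrd({\mathcal K})$. Since $N\geq2$, strong approximation for ${\rm SL}_N(\Q[G])$ gives $a\cdot1_N=k\gamma$ with $k\in{\mathcal K}$ and $\gamma\in{\rm GL}_N(\Q[G])$. Then $P^N=\Lambda^N\gamma$, and $\gamma=k_p^{-1}$ at $p$. Take for $\alpha$ right multiplication by $\gamma^{-1}$.
\end{proof}

\section{A refined Euler characteristic}\label{refined}

\subsection{}\label{paths}
We write $\K$ and ${\bf G}$ for the $\Kr$-theory spectra of perfect complexes and of coherent sheaves. Let ${\rm Rep}$ be the symmetric monoidal stable $\infty$-category of perfect complexes of $\Z$-modules with $G$-action, and put
$$
y=n-[\Lambda]\in\pi_0\K({\rm Rep}).
$$
We have $y^2=ny$, and $yV=nV$ for $V\in I_G$. For a $\K({\rm Rep})$-module $M$, let $\Gamma_yM$ be the fiber of $M\to M[1/y]$. For a $\Z[y]$-module $A$, let $\Theta(A)$ be the cokernel of $A\to A[1/y]$. There is an exact sequence
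\begin{equation}\label{theta}
0\to\Theta(\pi_1M)\to\pi_0\Gamma_yM\to\pi_0M .
\end{equation}

The spectrum $\Gamma_yM$ is the colimit of the fibers of the maps $y^j:M\to M$. So an element of $\pi_0\Gamma_yM$ is represented by a point $x$ of $\Omega^\infty M$ and a path $h$ from $y^jx$ to $0$. If $\gamma$ is a path from $x$ to $0$, then this element is
\begin{equation}\label{loop}
u/y^j\in\Theta(\pi_1M),\qquad\hbox{where } u=h-y^j\gamma\in\pi_1M .
\end{equation}

\subsection{}
Let $\oo$ be $\Z$, $\Z_\ell$ or a field of characteristic zero, and let $X\to Y$ be a $G$-torsor with $Y$ projective over $\oo$. A representation $V$ over $\oo$ defines a vector bundle $V_X$ on $Y$. By the projection formula, the functor $\F\mapsto{\bf R}\Gamma(X,\pi^*\F)$ is linear over the category of such representations. In particular it gives a map of $\K({\rm Rep})$-modules ${\bf G}(Y)\to\K(\oo[G])$.

The element $y$ acts on $\Gr_*(Y)$ through an element of rank zero in $\Kr_0(Y)$, hence nilpotently. Thus $\Gamma_y{\bf G}(Y)={\bf G}(Y)$, and the Euler characteristic lifts canonically to a homomorphism
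$$
\tilde\chi:\Gr_0(Y)\to\pi_0\Gamma_y\K(\oo[G]).
$$
Let $\tilde\chi_0$ be its value on the structure sheaf of the trivial torsor over $\Spec\oo$. Put
$$
\xi(\F)=\tilde\chi(\F)-r\cdot\tilde\chi_0,
$$
where $r$ is the ordinary Euler characteristic of $\F$ on the generic fiber of $Y$. This commutes with flat base change among the rings considered.

If $\oo=\Z$, the image of $\xi(\F)$ in $\Kr_0(\Lambda)$ is the class of rank zero corresponding to $\bar\chi^P(\F)$. If $\oo$ is a field, its image in $\Kr_0(\oo[G])$ has degree zero and is killed by a power of $y$, so it vanishes. The same holds for $\oo=\Z_\ell$, because $\Kr_0(\Z_\ell[G])$ injects into $\Kr_0(\Q_\ell[G])$. In these two cases, therefore, $\xi(\F)\in\Theta(\Kr_1(\oo[G]))$.

\subsection{}
Let $L$ be a field of characteristic zero containing $\mu_{p^\infty}$. The functors $M\mapsto(V\otimes M)^G$ identify $\Kr_1(L[G])$ with $\Hom(R_G,L^*)$. For a torsor over $L$, write $\xi(\F)=u/y^j$ and set, for $V\in I_G$,
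$$
\langle\F,V\rangle=u(V)\otimes n^{-j}\ \in\ L^*\otimes\Q_p/\Z_p=\Hom(\Gal(\bar L/L),\mu_{p^\infty}).
$$
This is well defined because $yV=nV$, and it is additive in $\F$ and in $V$. For $V'\in R_G$ we have
\begin{equation}\label{linear}
\langle V'_X\otimes\F,V\rangle=\langle\F,V'V\rangle ,
\end{equation}
since $\tilde\chi$ is $R_G$-linear and $V'\tilde\chi_0=(\deg V')\tilde\chi_0$. For a subgroup $H$, with $q:X/H\to Y$ the projection, and for $V\in I_H$, we have
\begin{equation}\label{induce}
\langle\F,\Ind_H^GV\rangle=\langle q^*\F,V\rangle .
\end{equation}
Indeed, $y$ restricts to $[G:H]$ times the corresponding element $y_H$, and inverting $y_H$ already inverts $p$. So $y$ and $y_H$ define the same functor $\Gamma$, and restriction to $H$ carries $\tilde\chi(\F)$ to $\tilde\chi(q^*\F)$. Applying this also to the trivial torsor shows that it carries $\xi(\F)$ to $\xi(q^*\F)$.

Let $I_j\subset I_G$ be the subgroup generated by the elements
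$$
\Ind_H^G\bigl((\lambda_1-1)\cdots(\lambda_j-1)\bigr),
$$
where $H$ is any subgroup and the $\lambda_i$ are linear characters of $H$. Brauer's induction theorem in degree zero says that $I_1=I_G$.

\begin{lemma}\label{dimension}
If $\dim Y\leq d$, then $\langle\F,V\rangle=0$ for all $V\in I_{d+2}$.
\end{lemma}

\begin{proof}
By (\ref{linear}) and (\ref{induce}), it suffices to show that $\prod_{i=1}^{d+1}((\lambda_i)_X-1)$ kills $\Gr_0(X/H)$. Each factor lowers the filtration by dimension of support by one.
\end{proof}

\begin{lemma}\label{kummer}
Let $Y=\Spec L$, and let $X$ be given by $\rho:\Gal(\bar L/L)\to G$. Then $\langle\O_Y,V\rangle=(\det V\circ\rho)^{\pm1}$, with a sign depending only on conventions.
\end{lemma}

\begin{proof}
We represent $\xi(\O_Y)$ by $x=\O_X-L[G]$ and a path $h$ from $yx$ to $0$, obtained from paths in $\K(L)$ for $X$ and for the trivial torsor. A normal basis gives a path $\gamma$ from $x$ to $0$. Over $\bar L$, a trivialization of the torsor gives a second such path $\gamma_0$. The loop $h-y\gamma_0$ is induced from $\Kr_1(\bar L)$, so it is trivial on $I_G$.

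The loop $u$ of (\ref{loop}) therefore satisfies $u(V)=b(V)^n$ for $V\in I_G$, where $b=\gamma_0-\gamma\in\Kr_1(\bar L[G])$. Up to inversion, $b$ is the Lagrange resolvent of the normal basis, so $\sigma(b(V))/b(V)=\det V(\rho(\sigma))^{\pm1}$. The left side is the Kummer character of $u(V)\otimes1/n$.
\end{proof}

\section{Torsors over $\Z_p$}\label{local}

\subsection{}
We write $\TC$ for $p$-completed topological cyclic homology, and use the following results.

\begin{enumerate}
\item[(T1)] The cyclotomic trace $\K\to\TC$ is a lax symmetric monoidal transformation [BGT].
\item[(T2)] For an \'etale map of commutative rings $A\to B$, we have $\THH_*(B)=\THH_*(A)\otimes_AB$. Also, $\THH$ satisfies Zariski descent [GH].
\item[(T3)] The functor $\TC/p$ commutes with colimits of uniformly bounded below cyclotomic spectra, and $\TC$ lowers connectivity by at most one [CMM, \S 2].
\item[(T4)] For a finite $\Z_p$-algebra $A$, not necessarily commutative, $\TC(A)$ agrees in degrees $\geq0$ with the $p$-completion of ${\rm holim}_i\,\K(A/p^i)$. Moreover $\TC_{-1}(\Z_p)=\Z_p$, and $\TC_i(\Z_p)=0$ for $i<-1$ [HM].
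\end{enumerate}

The group $\Kr_1(\Z_p[G])=\varprojlim\Kr_1(\Z/p^i[G])$ is the product of $\mu_{p-1}$ and a pro-$p$ group [O, Ch.~2]. Since $\Theta$ vanishes on finite modules, (T4) gives
\begin{equation}\label{trace}
\Theta(\Kr_1(\Z_p[G]))\xrightarrow{\ \sim\ }\Theta(\TC_1(\Z_p[G])).
\end{equation}

\begin{lemma}\label{descent}
For a $G$-torsor $X\to Y$ with $Y$ projective over $\Z_p$, the transfer $\TC(X)_{hG}\to\TC(Y)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $A\to B$ be a $G$-Galois extension of rings. By (T2), the groups $\THH_*(B)$ have no higher $G$-homology, and $\pi_*(\THH(B)_{hG})=\THH_*(A)\otimes_AB_G$. The transfer is $\THH_*(A)$-linear, and in degree zero it is the trace $B_G\to A$, an isomorphism. Using a finite affine cover of $Y$, we see that $\THH(X)_{hG}\to\THH(Y)$ is an equivalence of bounded below cyclotomic spectra.

By (T3), our map is an equivalence modulo $p$. Its source is $p$-complete, because $\TC(X)$ is bounded below and the classifying space of $G$ has finite skeleta. Hence it is an equivalence.
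\end{proof}

\subsection{}
For $g\in G$, let $\xi_g$ be the invariant $\xi(\O)$ of the $G$-torsor over $\Spec\Z_p$ with Frobenius $g$. Note that $\xi_1=0$.

\begin{prop}\label{localprop}
The element $\xi_g$ depends only on the image of $g$ in $G^{\rm ab}$. For every $G$-torsor $X\to Y$ with $Y$ projective over $\Z_p$, and every $\F$, we have $\xi(\F)=\xi_g$ for some $g$.
\end{prop}

\begin{proof}
Let ${\mathcal C}$ be an idempotent complete $\Z$-linear stable $\infty$-category with $G$-action. Its homotopy orbit category ${\mathcal C}_{hG}$ is the thick subcategory generated by the induced objects in the category of equivariant objects (see [CMNN, \S 2]). The category ${\rm Rep}$ acts equivariantly on ${\mathcal C}$ through the forgetful functor. So by (T1) the assembly map $\TC({\mathcal C})_{hG}\to\TC({\mathcal C}_{hG})$ is a map of $\K({\rm Rep})$-modules, natural in ${\mathcal C}$.

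We have $\Perf(X)_{hG}=\Perf(Y)$ and $\Perf(\Z_p)_{hG}=\Perf(\Z_p[G])$. The equivariant functor ${\bf R}\Gamma(X,-\otimes\pi^*\F):\Perf(X)\to\Perf(\Z_p)$ therefore gives a commutative diagram of $\K({\rm Rep})$-modules
$$
\begin{CD}
\TC(X)_{hG}@>\sim>>\TC(Y)@<<<\K(Y)\\
@VVV @VVV @VVV\\
\TC(\Z_p)_{hG}@>>>\TC(\Z_p[G])@<<<\K(\Z_p[G]).
\end{CD}
$$
The equivalence is that of Lemma \ref{descent}. Inverting $y$ kills the top row. It also kills $\TC(\Z_p)$, on which $y$ acts by its rank $0$, and hence kills $\TC(\Z_p)_{hG}$. Now apply $\Gamma_y$ and follow the element $1\in\Kr_0(Y)$. We find that the trace of $\tilde\chi(\F)$ lies in the image of
$$
\pi_0(\TC(\Z_p)_{hG})\to\pi_0\Gamma_y\TC(\Z_p[G]).
$$
The same holds for $\tilde\chi_0$, and so for $\xi(\F)$.

The action of $G$ on the spectrum $\TC(\Z_p)$ is trivial. By (T4),
$$
\pi_0(\TC(\Z_p)_{hG})=\TC_0(\Z_p)\oplus{\rm H}_1(G,\TC_{-1}(\Z_p))=\TC_0(\Z_p)\oplus G^{\rm ab}.
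$$
The projection to the first summand factors through $\TC_0(\Z_p[G])$, by means of the augmentation. Since $\xi(\F)$ vanishes in $\Kr_0(\Z_p[G])$, its trace comes from the summand $G^{\rm ab}$. By (\ref{theta}) and (\ref{trace}), the invariant $\xi(\F)$ takes at most $\#G^{\rm ab}$ values as $X$, $Y$ and $\F$ vary.

The field $\Q_p(\mu_{p^\infty})$ is totally ramified over $\Q_p$. So Lemma \ref{kummer} shows that $\xi_g$ determines $\det V(g)$ for all $V\in I_G$, and thus determines the image of $g$ in $G^{\rm ab}$. Both assertions follow by counting.
\end{proof}

\section{Torsors over $\Z$}\label{global}

\subsection{}
Now let $Y$ be projective and flat over $\Z$, with fibers of dimension at most $d$. Put $L=\Q(\mu_{p^\infty})$ and $\Omega=\Gal(L/\Q)$. Let ${\mathfrak A}$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $L$. We write $\langle\F,V\rangle$ for the pairing obtained after base change to $L$.

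\begin{prop}\label{upper}
The map $V\mapsto\langle\F,V\rangle$ is an $\Omega$-equivariant homomorphism $I_G\to\Hom({\mathfrak A},\mu_{p^\infty})$. The class $\bar\chi^P(\F)$ is represented by an idele $f\in J$ with the following property. There is a power $q$ of $p$ and, for each irreducible $\phi$, an element $a_\phi\in\Q(\phi)^*$ such that
\begin{equation}\label{idele}
f(\phi)^q\in a_\phi U^p,\qquad a_\phi\otimes1/q=\pm\langle\F,\phi-\deg\phi\rangle .
\end{equation}
In particular, $\bar\chi^P(\F)\in\Cl^\tau(\Lambda)$.
\end{prop}

\begin{proof}
Represent $\xi(\F)$ by a point $x$ and a path $h$ from $y^jx$ to $0$, and put $q=n^j$. Projective $\Lambda$-modules are locally free. So we can choose paths $\gamma$ and $\gamma_\ell$ from $x$ to $0$ over $\Q[G]$ and over each $\Z_\ell[G]$, which agree for almost all $\ell$. The loops $f_\ell=\gamma_\ell-\gamma$ form an idele $f$ that represents $\bar\chi^P(\F)$, up to a sign which we may ignore. Let $u\in\Kr_1(\Q[G])$ and $u_\ell\in\Kr_1(\Z_\ell[G])$ be the loops given by (\ref{loop}). Then
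\begin{equation}\label{compare}
f_\ell(V)^q=u(V)\,u_\ell(V)^{-1}\qquad(V\in I_G).
\end{equation}

The map $V\mapsto\langle\F,V\rangle=u(V)\otimes1/q$ is equivariant because $u$ is defined over $\Q$. Each $u_\ell(V)$ is a unit, so by (\ref{compare}) the extension $L(u(V)^{1/q})/L$ is unramified outside $p$. By Proposition \ref{localprop}, the base change of $\xi(\F)$ to $\Z_p$ is $\xi_g$ for some $g$. By Lemma \ref{kummer}, the extension is then unramified at $p$ too, and the Kummer character takes the value $\det V(g)^{\pm1}$ on Frobenius.

For large $i$, adjoining $u(V)^{1/q}$ therefore gives an unramified abelian extension of $\Q(\mu_{p^i})$. The prime above $p$ is principal, so it splits in this extension. Thus $\det V(g)=1$ for all $V\in I_G$, the image of $g$ in $G^{\rm ab}$ is trivial, and $\xi_g=0$.

This says that $u_p/y^j=0$ in $\Theta(\Kr_1(\Z_p[G]))$. After increasing $j$ and changing $\gamma_p$ by a loop, we may assume that $u_p$ is trivial. Finally, multiply $f$ by the idele $V\mapsto f(1)^{-\deg V}$. This does not change its values on $I_G$, nor its class, since $\Cl(\Z)=0$. Now $f(\phi)=f(\phi-\deg\phi)$, and (\ref{compare}) gives (\ref{idele}) with $a_\phi=u(\phi-\deg\phi)$.

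It follows that $f^{2q}\in C^+U^p$, so $f$ defines a torsion element of $\XX(G)$. Its image is $\bar\chi^P(\F)$, because that class is $p$-primary by Lemma \ref{sylow}.
\end{proof}

\subsection{}
We next bring in the dimension.

\begin{prop}\label{odd}
Let $p$ be odd. Then $m_{d+1}(G)\cdot\bar\chi^P(\F)=0$. If $p$ satisfies Vandiver's conjecture, then $\bar\chi^P(\F)\in{\rm D}(\Lambda)$. If $p$ is regular, then $\bar\chi^P(\F)=0$.
\end{prop}

\begin{proof}
Put $K=\Q(\phi)$. We begin with the following observation.

\smallskip
$(*)$ {\sl If an idele $z$ of $K$ satisfies $z^q\in aU^p$, where $a\in K^*$ and $a\otimes1/q=0$ in $L^*\otimes\Q_p/\Z_p$, then $z$ is trivial in $\XX_\phi$.}
\smallskip

Indeed, ${\rm H}^1(\Gal(L/K),\mu_{p^\infty})=0$ since $p$ is odd. So $a\otimes1/q$ vanishes already over $K$, and $a$ is $b^q$ times a root of unity for some $b\in K^*$. Then $z/b$ is a unit away from $p$ and a root of unity at the unique prime above $p$. The $p$-power roots of unity of that completion lie in $K$, which proves $(*)$.

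For $c\in\Z_p^*$, the element $\sigma_c\in\Omega$ acts on $I_j/I_{j+1}$ as multiplication by $c^j$, and this quotient is killed by $n$. Both facts follow from $\lambda^c-1\equiv c(\lambda-1)$ modulo $(\lambda-1)^2$. The subgroup of $\Hom({\mathfrak A},\mu_{p^\infty})$ on which every $\sigma_c$ acts as $c^j$ is dual to
$$
{\mathfrak A}(j-1)_\Omega\simeq{\rm H}^2(\Z[1/p],\Z_p(j)).
$$
This standard isomorphism is codescent for ${\rm H}^2$; it uses that each $\Q(\mu_{p^i})$ has a single prime above $p$, which is principal.

The group on the right vanishes for $j=1$. For even $j$, its order is the $p$-part of the numerator of $B_j/j$, by the theorem of Mazur and Wiles [MW]. For odd $j\geq3$, it is a quotient of $\Kr_{2j-2}(\Z)$ by [DF], and it vanishes if $p$ satisfies Vandiver's conjecture. (See [We, VI.8 and VI.10] for these facts.) So its order divides $e(j)$ for all $j\geq2$.

An equivariant homomorphism $I_j/I_{j+1}\to\Hom({\mathfrak A},\mu_{p^\infty})$ is therefore zero for $j=1$, and is killed by $\gcd(e(j),n)$ for $j\geq2$. By Lemma \ref{dimension} and descending induction on $j$, the integer $m_{d+1}(G)$ kills $\langle\F,-\rangle$. Applying $(*)$ to $f(\phi)^{m_{d+1}(G)}$ gives the first assertion.

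If $p$ is regular, then ${\mathfrak A}=0$ and $(*)$ applies to $f(\phi)$ itself. If $p$ satisfies Vandiver's conjecture, then complex conjugation acts as $-1$ on ${\mathfrak A}$ [W, Cor.~10.6], and so trivially on $\Hom({\mathfrak A},\mu_{p^\infty})$. Applying $(*)$ to $f(\phi)/\overline{f(\phi)}$, we see that the image of $f(\phi)$ in the $p$-class group of $K$ is fixed by conjugation. That group is a quotient of ${\mathfrak A}$, so the image is zero. As this holds for every $\phi$, the class lies in ${\rm D}(\Lambda)$.
\end{proof}

\section{Cones}\label{cones}

\subsection{}
In this section all schemes are quasi-projective over $\Z'=\Z[1/p]$. We write $\Kr_i(G,-)$ and $\Gr_0(G,-)$ for the equivariant groups. For a closed $G$-stable $Z\subset W$ we use the exact localization sequence
\begin{equation}\label{TT}
\Kr_1(G,W-Z)\to\Kr_0(G,W\hbox{ on }Z)\to\Kr_0(G,W)\to\Kr_0(G,W-Z),
\end{equation}
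which is natural for pull-back. This is the equivariant Thomason--Trobaugh theorem; see [KR] over a field and [HK] in general. For a class with proper support, $\chi$ denotes the ordinary Euler characteristic on the fiber over $\Q$.

\begin{prop}\label{base}
There are a projective $G$-scheme $Z$ over $\Z'$, an ample equivariant line bundle $\L$ on $Z$ and a class $\Gg_Z\in\Gr_0(G,Z)$ such that:

i) the stabilizer of each geometric point acts faithfully on the fiber of $\L$;

ii) $\chi(\Gg_Z)$ is prime to $p$.
\end{prop}

\begin{proof}
Let ${\rm Fl}$ be the scheme of complete flags in $\Z'[G]$, with relative dimension $\delta$ and tautological line bundles $\L_1,\ldots,\L_n$. Choose $\kappa$ with $(p-1)\kappa\geq\delta+2$, and put
$$
r=(p+1)\kappa+1,\qquad T={\rm Fl}\times\PP(\Z'[G]^r).
$$
Let $\M_1,\ldots,\M_{2\kappa n}$ be a list containing $\kappa$ copies of each of the bundles
$$
\L_i^{\otimes p}\otimes\O(p),\qquad\L_i^{\otimes p}\otimes\O(1)\qquad(1\leq i\leq n).
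$$
Let $\Hh$ be the pull-back to $T$ of the $p^2$-th power of an ample line bundle on $T/G$.

The stabilizer $H$ of a geometric point of $T$ preserves a complete flag in the regular representation. Hence $H$ is abelian, and each character of $H$ occurs $n/\#H$ times among the fibers of the $\L_i$. Stratify $T\otimes\Z'[\mu_n]$ according to $H$ and to its characters on the $\L_i$ and on $\O(1)$. Call a stratum {\sl bad} if the character $\lambda$ on $\O(1)$ is not faithful. A stratum has Krull dimension at most $\delta+rn/\#H$.

On a bad stratum, $H$ acts trivially on at least $2p\kappa n/\#H$ of the $\M_j$. Indeed, if $H$ is not cyclic, the equation $\psi^p\lambda^p=1$ has at least $p^2\geq2p$ solutions $\psi$. If $H$ is cyclic, then $H\neq1$ and $\lambda$ is a $p$-th power, so each of the equations $\psi^p\lambda^p=1$ and $\psi^p\lambda=1$ has $p$ solutions. Since $2p\kappa-r\geq\delta+1$, this number of bundles exceeds the dimension of the stratum.

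Given finitely many points of $T$ at which inertia acts trivially on $\M_j$, some $\M_j\otimes\Hh^{m}$ has an invariant section that vanishes at none of them. To see this, note that $\M_j$ descends to a line bundle near their images in $T/G$. Take a generator over the semilocal ring of these images and clear denominators.

Now choose invariant sections $s_j$ of $\M_j\otimes\Hh^{m_j}$ successively. On each bad stratum where $H$ acts trivially on $\M_j$, we require $s_j$ to be non-zero at the generic points of the locus $s_1=\cdots=s_{j-1}=0$. Each such step lowers the dimension of that locus. So the common zero scheme $Z$ of the $s_j$ misses every bad stratum, and $\L=(\O(1)\otimes\Hh)|_Z$ is ample and satisfies (i).

Put $w=(p+1)\kappa n\leq rn-1$. The ring $\Kr_0(T_\Q)$ is generated by equivariant line bundles. Hence there is a class in $\Kr_0(G,T)$ whose image in $\Kr_0(T_\Q)$ is the class of $\{{\rm point}\}\times\PP^w$. Let $\Gg_Z$ be its product with the class in $\Gr_0(G,Z)$ of the homology of the Koszul complex of the $s_j$. Then
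$$
\chi(\Gg_Z)=\chi\Bigl(\PP^w_\Q,\ \prod_j(1-\O(-d_j))\Bigr),
$$
where $\kappa n$ of the $d_j$ are congruent to $p$ modulo $p^2$, and the other $\kappa n$ are congruent to $1$. Put $\eta=1-\O(-1)$. In $\Kr_0(\PP^w_\Q)/p={\bf F}_p[\eta]/(\eta^{w+1})$, the two kinds of factors are unit multiples of $\eta^p$ and of $\eta$. The product is thus a non-zero multiple of $\eta^w$, the class of a point. This proves (ii).
\end{proof}

\subsection{}
We need to compare powers of $1-\L$ with representations of $G$.

\begin{lemma}\label{associate}
Let $Z$ and $\L$ be as above, and let $N$ be a power of $p$. There are an integer $M\geq1$, a unit $v\in\Kr_0(G,Z)$ and an element $\theta\in N\cdot\Kr_0(\Z'[G])$ such that $\theta=v\,(1-\L)^M$ in $\Kr_0(G,Z)$.
\end{lemma}

\begin{proof}
A geometric point of $Z$ and an element $g$ of its stabilizer define a ring homomorphism $\Kr_0(G,Z)\to\Z[\mu_n]$, the Brauer trace of $g$ on the fiber. We claim that an element $x$ killed by all these homomorphisms is nilpotent.

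Over a local ring of $Z/G$, equivariant bundles are projective modules over a finite algebra, the skew group ring. Their classes are detected on the geometric closed fiber. Hence $x$ vanishes on the members of a finite cover of $Z$ by $G$-stable open sets. By (\ref{TT}) it lifts to classes supported on their complements. The product of these lifts has empty support, which proves the claim.

Let $S\subset\Kr_0(G,Z)$ be the subring generated by $\L$ and the permutation representations. By the claim, $\L^n-1$ is nilpotent, so $S$ is finite over $\Z$. The claim also shows that the traces embed the reduced ring $\bar S=S_{\rm red}$ in a finite product of copies of $\Z[\mu_n]$.

Take a large multiple $M_0$ of $\varphi(n)$, where $\varphi$ is Euler's function. The Burnside ring of $G$ contains every system of marks divisible by $n$. So there is an element $\theta_0$, equal to $N$ times a virtual permutation representation, with character
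$$
\theta_0(1)=0,\qquad\theta_0(g)=p^{M_0/\varphi({\rm ord}\,g)}\quad(g\neq1).
$$
By Proposition \ref{base} (i), the trace of $g$ on $\L$ is a root of unity of the same order as $g$. Hence $(1-\L)^{M_0}$ and $\theta_0$ differ by a unit factor in the maximal order of $\bar S\otimes\Q$. A power of that unit is a unit of $\bar S$. We thus obtain a power $a$ of $1-\L$ and a unit multiple $b$ of a power of $\theta_0$ with $a=b+\varepsilon$, where $\varepsilon^c=0$ for some $c$.

The ring $S\otimes\Q$ is Artinian, so $Db^{c'}\in b^{c'+c}S$ for some positive integers $D$ and $c'$. Choose $j\geq c+c'$ divisible by $D\cdot c!$. Then $\binom ji b^{j-i}\in b^jS$ for $1\leq i<c$. By the binomial theorem, $a^j=b^j(1+\varepsilon')$ with $\varepsilon'$ nilpotent. The lemma follows, with $\theta$ a power of $\theta_0$.
\end{proof}

\begin{prop}\label{cone}
Let $N$ be a power of $p$. There is an affine $G$-scheme $W$ of finite type over $\Z'$, with a fixed section $s$ outside which $G$ acts freely, and there are classes $E\in\Kr_0(G,W\hbox{\rm\ on }s)$ and $\Gg\in\Gr_0(G,W)$, such that $s^*E$ is divisible by $N$ in $\Kr_0(\Z'[G])$ and $\chi(E\cdot\Gg)$ is prime to $p$.
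\end{prop}

\begin{proof}
Take $M$, $v$ and $\theta$ from Lemma \ref{associate}. Let $q:\tilde W\to Z$ be the vector bundle with algebra ${\rm Sym}(\L^{\oplus M})$, and put
$$
W=\Spec\Bigl(\Z'\oplus\bigoplus_{j>0}{\rm H}^0(Z,{\rm Sym}^j(\L^{\oplus M}))\Bigr).
$$
This is the cone over $Z\times\PP^{M-1}$ for the ample bundle $\L\boxtimes\O(1)$; let $s$ be its vertex. The natural map $\rho:\tilde W\to W$ is proper, contracts the zero section $Z$ into $s$, and identifies $\tilde W-Z$ with $W-s$. By Proposition \ref{base} (i), $G$ acts freely there.

Let $\tilde E\in\Kr_0(G,\tilde W\hbox{ on }Z)$ be $v$ times the class of the Koszul complex of the zero section. Its image in $\Kr_0(G,\tilde W)$ is $v(1-\L)^M=\theta$. So $\theta$ vanishes on $W-s$, and by (\ref{TT}) it is the image of some $E\in\Kr_0(G,W\hbox{ on }s)$. The difference $\rho^*E-\tilde E$ is the boundary of an element of $\Kr_1(G,W-s)$. Subtracting from $E$ the boundary of the same element, we arrange that $\rho^*E=\tilde E$. We still have $s^*E=\theta$.

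Put $\Gg=\rho_*q^*(v^{-1}\Gg_Z)$. The projection formula gives
$$
\chi(E\cdot\Gg)=\chi(\tilde E\cdot q^*(v^{-1}\Gg_Z))=\chi(\Gg_Z),
$$
which is prime to $p$.
\end{proof}

\section{Compactifying and moving}\label{moving}

\subsection{}
So far we have no control in characteristic $p$. We gain it by keeping only an \'etale neighborhood of the vertex.

\begin{prop}\label{compact}
Let $W=\Spec A$ be a $G$-scheme of finite type over $\Z'$, with a fixed section $s$ outside which $G$ acts freely. Then there are:

i) an equivariant \'etale map $W'\to W$ which is an isomorphism over $s$;

ii) an equivariant open immersion of $W'$ in a projective $G$-scheme $\bar W$ over $\Z$;

iii) a $G$-stable closed subscheme $F\subset\bar W$, finite over $\Z$, such that $F\cap W'=s$ and $G$ acts freely on $\bar W-F$.
\end{prop}

\begin{proof}
Let $\mm_A$ be the ideal of $s$, and put $A_0=A^G$ and $\mm=\mm_A\cap A_0$. Write $A$ as an equivariant quotient of $\Z'[x_1,\ldots,x_a]$, where $G$ permutes the variables and their images lie in $\mm_A$. Introduce further variables $w_{i,g}$, for $1\leq i\leq r$ and $g\in G$, permuted freely by $G$. Each $\phi\in A^r$ gives an equivariant substitution $w_{i,g}\mapsto g(\phi_i)$.

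\smallskip
{\sl Step 1: linear forms.} Away from $s$, the algebra $A$ is finite \'etale of rank $n$ over $A_0$. Write $\Spec A_0-s$ as a union of open sets $D(f_0),\ldots,D(f_\delta)$ over which $A$ is free. Choose maps $e_j:A_0^n\to f_jA$ that are isomorphisms onto $A$ over $D(f_j)$. At each point outside $s$, every $e_j:A_0^n\to A$ is bijective or zero, and at least one is bijective.

Multiplication by $\sum_je_jT^j$ sends polynomials in $T$ of degree $<r-\delta$ with coefficients in $A_0^n$ to polynomials of degree $<r$ with coefficients in $A$. Considering lowest terms shows that this map is injective on every fiber outside $s$. We obtain $b=n(r-\delta)$ vectors $c\in A^r$ that are linearly independent at every such point.

Lift the coordinates of each $c$ to polynomials $\tilde c_i$ in $x$ and form $\sum_{i,g}g(\tilde c_i)w_{i,g}$. After multiplying by a power of $p$, this gives invariant polynomials $l_1,\ldots,l_b\in\Z[x,w]$, linear in $w$. Up to that power of $p$, their values at $\phi$ are $\sum_i{\rm Tr}(c_i\phi_i)$. The trace form is perfect outside $s$, so the map $(l_1,\ldots,l_b):A^r\to A_0^b$ is surjective there. Fix $r$ so large that $b\geq a+rn/p+2$, and then $e\geq1$ such that $\mm^e$ kills the cokernel.

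Fix also $\nu$ with $\mm_A^{\nu-1}\cap A_0\subset\mm^{2e+1}$. This is possible because $\mm_A$ is the radical of $\mm A$ and $A_0$ is a direct summand of $A$.

\smallskip
{\sl Step 2: a projective scheme.} In ${\rm Proj}\,\Z[x,w,t]$, with $t$ invariant, let $\sigma$ be the section $x=w=0$ and $B$ the locus of non-trivial inertia. In every characteristic, including $p$, an element of order $p$ has eigenspaces of dimension at most $a+rn/p+1$. So $B$ has Krull dimension at most $a+rn/p+1$, which is less than $b$.

We choose invariant forms
$$
\Phi_i=t^{m_i}l_i^{\rm hom}+h_i,\qquad m_i>0,\quad h_i\in(x,w)^\nu\qquad(1\leq i\leq b),
$$
where $l_i^{\rm hom}$ is a homogenization of $l_i$. We require $\Phi_i$ to be non-zero at the generic points of $(B-\sigma)\cap\{\Phi_1=\cdots=\Phi_{i-1}=0\}$. The invariant forms in $(x,w)^\nu$ have zero set $\sigma$. So prime avoidance in the graded ring of invariants gives such a form $h_i$ that vanishes at exactly those of the generic points where $t\,l_i^{\rm hom}$ does not. Replacing $h_i$ by a power, we can match the degrees, and the resulting $\Phi_i$ is as required.

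The scheme $T=\{\Phi_1=\cdots=\Phi_b=0\}$ does not meet $B-\sigma$. Thus $G$ acts freely on $T-\sigma$.

\smallskip
{\sl Step 3: solving the equations.} We follow the proof of Tougeron's theorem. Write $\phi$ as a linear combination of generators of the $A_0$-module $A^r$, with a vector $u$ of invariant unknowns as coefficients. The equations $\Phi_i(x,\phi,1)=0$ have coefficients in $A_0$ and take the form
\begin{equation}\label{system}
c_0+D_0u+D_1u+Q(u)=0 .
\end{equation}
Here $D_0$ comes from the $l_i$, the entries of $c_0$ and $D_1$ lie in $\mm^{2e+1}$, and $Q$ has no terms of degree less than $2$.

Let $a_1,a_2,\ldots$ generate $\mm^e$, and choose matrices $N_j$ with $D_0N_j=a_j\cdot{\rm id}$. Substitute $u=\sum_{i,j}a_iN_jz_{ij}$, where each $z_{ij}$ is a vector of $b$ unknowns. The left side of (\ref{system}) becomes
$$
\sum_{i,j}a_ia_j\bigl(z_{ij}+Q_{ij}(z)\bigr),
$$
where the constant and linear coefficients of $Q_{ij}$ lie in $\mm$. Modulo $\mm$, the square system $z_{ij}+Q_{ij}(z)=0$ has the solution $z=0$, with Jacobian matrix the identity. Localizing its solution scheme gives an \'etale $A_0$-algebra $A_0'$ with $A_0'/\mm A_0'=\Z'$. Over $A_0'$, the system (\ref{system}) has a solution $u\equiv0$ modulo $\mm$.

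Put $W'=\Spec(A\otimes_{A_0}A_0')$. The solution defines an equivariant map $(x:\phi:1):W'\to T$. It is quasi-finite, because its $x$-component is, and the inverse image of $\sigma$ is $s$. By Zariski's main theorem, $W'$ is open in a finite $T$-scheme $\bar W$. We can take $\bar W$ to be a $G$-scheme, by using a sufficiently large $G$-stable finite subalgebra of the integral closure. Let $F$ be the inverse image of $\sigma$ in $\bar W$.
\end{proof}

\subsection{}
We can now produce torsors.

\begin{prop}\label{move}
Let $N>1$ be a power of $p$. Let $\bar W$ be a projective $G$-scheme over $\Z$, on which $G$ acts freely outside a $G$-stable closed subscheme $F$ that is finite over $\Z$. Suppose that $E\in\Kr_0(G,\bar W[1/p])$ becomes divisible by $N$ on $F[1/p]$, and that $\chi(E\cdot\Gg)$ is prime to $p$ for some equivariant coherent sheaf $\Gg$ on $\bar W$. Then the image $t\in\Cl(\Lambda)$ of any element of $\XX(G)$ killed by $N$ lies in $\RR(G)$.
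\end{prop}

\begin{proof}
Let $\Hh$ be the pull-back of an ample line bundle on $\bar W/G$. The image of $F$ in $\bar W/G$ is finite over $\Z$, so its Picard group is finite. By Serre's vanishing theorem, for any closed $G$-stable set disjoint from $F$, some power of $\Hh$ has an invariant section that vanishes on this set and nowhere on $F$ (compare [GLL]). In particular, $F$ has a $G$-stable affine neighborhood $U$.

Write $E=[E_0]-[E_1]$ with $E_0$ and $E_1$ equivariant vector bundles. Equivariant bundles on $F[1/p]$ are projective modules over the skew group ring. So, after adding the same free $\O[G]$-module to $E_0$ and $E_1$, there is an isomorphism
$$
\psi:E_0\oplus E_2^N\xrightarrow{\ \sim\ }E_1\oplus Q^N\qquad\hbox{on }F[1/p].
$$
Here $E_2$ is a free $\O[G]$-module and $Q$ is an equivariant bundle on $F[1/p]$. Extend the $E_i$ to equivariant coherent sheaves on $\bar W$.

For an integer $m$ to be fixed below, take $P$ and $\alpha$ from Lemma \ref{module}, and let $\iota:P\to\Lambda$ be the inclusion. Choose an integer $\nu\equiv1$ modulo $p^m$ with $\nu\Lambda\subset P$. The matrix
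$$
\beta=\begin{pmatrix}1&\nu-1\\ 1-\nu&\nu(2-\nu)\end{pmatrix}
$$
defines an isomorphism $P\oplus\Lambda\to\Lambda\oplus P$, whose inverse is given by the adjugate matrix. It is congruent to $\iota\oplus\nu$ modulo $p^m$. Consider the sheaves
$$
\E=\bigl((E_0\oplus E_2^N)\otimes P\bigr)\oplus(E_1\otimes\Lambda),\qquad
\E'=\bigl((E_0\oplus E_2^N)\otimes\Lambda\bigr)\oplus(E_1\otimes P),
$$
with diagonal $G$-action, and the map $\Psi_0=(1\otimes\iota)\oplus(1\otimes\nu):\E\to\E'$.

On $F[1/p]$, the map $\psi$ identifies $\E$ and $\E'$ with
$$
\bigl(E_1\otimes(P\oplus\Lambda)\bigr)\oplus(Q\otimes P^N)\quad\hbox{and}\quad
\bigl(E_1\otimes(\Lambda\oplus P)\bigr)\oplus(Q\otimes\Lambda^N).
$$
So $\beta$ and $\alpha$ give an isomorphism $\E\to\E'$ on $F[1/p]$. It has the form
\begin{equation}\label{Psi}
\Psi=\Psi_0+\sum_ic_i\otimes p^m\gamma_i .
\end{equation}
The $\gamma_i$ are $\Lambda$-linear maps between the modules $P$ and $\Lambda$. The $c_i$ are finitely many equivariant maps between the bundles $E_0\oplus E_2^N$ and $E_1$ on $F[1/p]$. They are composed of $\psi^{\pm1}$, projections and inclusions, so they {\sl do not depend on $m$ or $P$}. Extend them equivariantly to $U[1/p]$, and fix $m$ so large that every $p^{m-1}c_i$ extends equivariantly to $U$.

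Formula (\ref{Psi}) now defines an equivariant map on $U$. It is an isomorphism near $F[1/p]$, since $\E$ and $\E'$ are locally free there. It is also an isomorphism at the points of characteristic $p$, since $\Psi_0$ is one and $\Psi\equiv\Psi_0$ modulo $p$. By the first paragraph, after replacing $\Hh$ by a power, there is an invariant section $h$ of $\Hh$ such that $F\subset\{h\neq0\}\subset U$ and $\Psi$ is an isomorphism on $\{h\neq0\}$.

For large $j$ we obtain equivariant maps on $\bar W$
$$
\E\otimes\Gg\ \xleftarrow{\ h^j\ }\ \E\otimes\Gg\otimes\Hh^{-j}\ \xrightarrow{\ h^j\Psi\ }\ \E'\otimes\Gg .
$$
Their kernels and cokernels are sheaves on a thickening of $\{h=0\}$, which is a projective scheme with free $G$-action. By \S\ref{devissage}, their Euler characteristics lie in $\RR(G)$.

For any equivariant coherent sheaf $\M$ on $\bar W$, the complex ${\bf R}\Gamma(\M\otimes P)={\bf R}\Gamma(\M)\otimes P$ is perfect over $\Lambda$. Its class in $\Cl(\Lambda)$ is $[{\bf R}\Gamma(\M)]\cdot t$, and the corresponding class with $\Lambda$ in place of $P$ is zero. Hence the three sheaves displayed above have perfect cohomology complexes. Since $Nt=0$, comparing the two outer ones gives
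$$
c\cdot t\in\RR(G),\qquad c=[{\bf R}\Gamma(E_0\otimes\Gg)]-[{\bf R}\Gamma(E_1\otimes\Gg)]\in\Gr_0(\Lambda).
$$

The rank of $c$ is $\chi(E\cdot\Gg)$, which is prime to $p$. The ring $\Gr_0(\Lambda)\otimes\Z_{(p)}$ is local, because $G$ is a $p$-group and, by a theorem of Swan, $\Gr_0(\Lambda)\to\Gr_0(\Q[G])$ has nilpotent kernel (see [P4, \S 2.1]). So $c$ acts bijectively on $\Cl(\Lambda)_p$ and on its submodule $\RR(G)$. Therefore $t\in\RR(G)$.
\end{proof}

\section{Galois module structure}\label{final}

\subsection{}
We first prove the equality in Theorem \ref{main1}. By Lemma \ref{sylow} we may assume that $G$ is a non-trivial $p$-group. Proposition \ref{upper} gives $\RR(G)\subset\Cl^\tau(\Z[G])$.

For the converse, let $N>1$ be a power of $p$ that kills the torsion of $\XX(G)$. Take $W$, $E$ and $\Gg$ from Proposition \ref{cone}; by additivity we may take $\Gg$ to be a sheaf. Apply Proposition \ref{compact}, and pull $E$ and $\Gg$ back to $W'$. The section $s$ is closed in $\bar W[1/p]$, so we can extend $E$ by zero to $\bar W[1/p]$. Extend $\Gg$ to any equivariant coherent sheaf on $\bar W$. These operations do not change $\chi(E\cdot\Gg)$.

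The scheme $F[1/p]$ is the disjoint union of $s$ and a scheme on which $E$ vanishes. So $E$ is divisible by $N$ on $F[1/p]$, and Proposition \ref{move} gives $\Cl^\tau(\Z[G])\subset\RR(G)$.

\subsection{}
Next we prove the last assertion of Theorem \ref{main1}. Let $G\neq1$ be any finite group and $t\in\RR(G)$. By \S\ref{devissage}, $-t=\bar\chi^P(\O_{X_0})$ for a torsor $X_0\to Y_0$ with $Y_0$ reduced and flat. Embed $X_0$ equivariantly in $\PP(\Z[G]^r)$. Let $B\subset\PP(\Z[G]^r)/G$ be the image of the non-free locus. It is disjoint from $Y_0$, and its codimension tends to infinity with $r$. We take $r$ large.

Suppose that $Y'\subset\PP(\Z[G]^r)/G$ is closed, integral and flat, has geometrically irreducible generic fiber, and contains $Y_0$ in codimension at least $2$. Consider the forms of a suitable large degree on $Y'$ that vanish on $Y_0$ and at no generic point of $Y'\cap B$. Such forms exist by prime avoidance. They include a coset of a sublattice of finite index with finitely many proper subspaces removed, so they are Zariski dense among the forms over $\Q$ that vanish on $Y_0$. By Bertini's theorem, one of them cuts out a geometrically irreducible divisor on $Y'_\Q$. Replace $Y'$ by the reduced closure of this divisor.

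Starting from $\PP(\Z[G]^r)/G$, after $\dim B+1$ steps we reach an integral flat scheme $Y_1$ that strictly contains $Y_0$ and misses $B$. It carries a $G$-torsor extending $X_0$.

Let ${\mathcal I}$ be the ideal of $Y_0$ in $Y_1$, and $\L$ an ample line bundle on $Y_1$. The function $j\mapsto\bar\chi^P(\L^{-j})$ is polynomial with values in a finite group, hence periodic. So $\sum_{j=0}^{m-1}\bar\chi^P(\L^{-j})=0$ for all sufficiently divisible $m$. For a large such $m$, choose a section of ${\mathcal I}\L^m$ with a simple zero along some prime divisor that meets the regular locus. Its $m$-th root defines an integral cyclic cover, whose algebra has the subalgebra
$$
\O\oplus{\mathcal I}\L^{-1}\oplus\L^{-2}\oplus\cdots\oplus\L^{1-m}.
$$
Let $Y$ be the spectrum of this subalgebra, and $X\to Y$ the pull-back of the torsor. Then $Y$ is integral, projective and flat, and $\bar\chi^P(\O_X)=-\bar\chi^P(\L^{-1}|_{Y_0})$. By periodicity again, we may replace $\L$ at the outset by a power for which $\bar\chi^P(\L^{-1}|_{Y_0})=\bar\chi^P(\O_{X_0})$. Then $\bar\chi^P(\O_X)=t$. This completes the proof of Theorem \ref{main1}. \qed

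\subsection{}
Now let $G$ be a $2$-group. Every number field contained in $\Q(\mu_{2^\infty})$ is $2$-rational: the Galois group of its maximal pro-$2$ extension that is unramified outside $2$ and split at infinity is a free pro-$2$ group (see [GJ]). Hence $\XX_\phi$ is torsion free unless $\phi$ is symplectic. In that case its torsion subgroup is generated by the complex conjugations. With Theorem \ref{main1}, this proves Corollary \ref{cor} (b) and shows that $\epsilon'(G)$ kills $\RR(G)$. By Weber's theorem these fields have odd narrow class number, so also $\RR(G)\subset{\rm D}(\Z[G])$.

Induction preserves the kernel subgroups. For an arbitrary finite group $G$, Theorem \ref{main2} and Corollary \ref{cor} (a) therefore follow from Lemma \ref{sylow}, Proposition \ref{odd} and the preceding paragraph. \qed

\subsection{}
It remains to prove Corollary \ref{cor} (c) and (d). Let $p$ be odd, let $\XX$ be the group $\XX_\phi$ for $\Q(\phi)=\Q(\mu_p)$, and let $A$ be the $p$-class group of that field. We use superscripts for the eigenspaces of $\Gal(\Q(\mu_p)/\Q)$ given by powers of the Teichm\"uller character. For even $k$ with $2\leq k\leq p-3$, the group $\XX^{(k)}$ is finite, by Leopoldt's conjecture for abelian fields [W, \S 5.5].

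For $G=\Z/p$ we have ${\rm D}(\Z[G])=0$ and $\Cl(\Z[G])_p=A$. By Theorem \ref{main1}, $\RR(G)$ contains $A^{(k)}$ for all these $k$, and hence contains the plus part of $A$. Together with (a), this proves (c).

Let $G=\Z/p\times\Z/p$, and suppose that $p$ divides $B_k$. Then $A^{(1-k)}\neq0$ by Ribet's theorem, and so $\XX^{(k)}\neq0$ by Kummer duality [W]. By Theorem \ref{main1}, $\RR(G)$ contains
$$
\Cl(\Z[G])_p^{(k)}={\rm coker}\bigl((1+I)^{(k)}\to(\XX^{(k)})^{p+1}\bigr),
$$
where $I$ is the augmentation ideal of $\Z_p[G]$. The quotient $(1+I^j)/(1+I^{j+1})$ lies in the $j$-th eigenspace and is generated by $j+1$ elements. Every non-trivial character maps $1+I^{p+1}$ into the $p$-th powers of $\Q_p(\mu_p)^*$. Since $k+p-1\geq p+1$, the image of $(1+I)^{(k)}$ in $(\XX^{(k)}/p)^{p+1}$ has dimension at most $k+1$. The cokernel thus has rank at least $p-k$, which proves (d). \qed

\begin{thebibliography}{CMNN}

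\bibitem[APS]{APS} M. Atiyah, V. Patodi, I. Singer, Spectral asymmetry and Riemannian geometry III. Math. Proc. Cambridge Philos. Soc. 79 (1976).

\bibitem[BGT]{BGT} A. Blumberg, D. Gepner, G. Tabuada, Uniqueness of the multiplicative cyclotomic trace. Adv. Math. 260 (2014).

\bibitem[C]{C} T. Chinburg, Galois structure of de Rham cohomology of tame covers of schemes. Ann. of Math. 139 (1994).

\bibitem[CMM]{CMM} D. Clausen, A. Mathew, M. Morrow, $K$-theory and topological cyclic homology of henselian pairs. J. Amer. Math. Soc. 34 (2021).

\bibitem[CMNN]{CMNN} D. Clausen, A. Mathew, N. Naumann, J. Noel, Descent and vanishing in chromatic algebraic $K$-theory via group actions. arXiv:2011.08233.

\bibitem[DF]{DF} W. Dwyer, E. Friedlander, Algebraic and \'etale $K$-theory. Trans. Amer. Math. Soc. 292 (1985).

\bibitem[F]{F} A. Fr\"ohlich, Galois module structure of algebraic integers. Springer, 1983.

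\bibitem[GH]{GH} T. Geisser, L. Hesselholt, Topological cyclic homology of schemes. Proc. Sympos. Pure Math. 67 (1999).

\bibitem[GJ]{GJ} G. Gras, J.-F. Jaulent, Note on $2$-rational fields. J. Number Theory 129 (2009).

\bibitem[GLL]{GLL} O. Gabber, Q. Liu, D. Lorenzini, Hypersurfaces in projective schemes and a moving lemma. Duke Math. J. 164 (2015).

\bibitem[Gr]{Gr} J. Greenlees, $K$-homology of universal spaces and local cohomology of the representation ring. Topology 32 (1993).

\bibitem[HK]{HK} M. Hoyois, A. Krishna, Vanishing theorems for the negative $K$-theory of stacks. Ann. K-Theory 4 (2019).

\bibitem[HM]{HM} L. Hesselholt, I. Madsen, On the $K$-theory of finite algebras over Witt vectors of perfect fields. Topology 36 (1997).

\bibitem[KR]{KR} A. Krishna, C. Ravi, Algebraic $K$-theory of quotient stacks. Ann. K-Theory 3 (2018).

\bibitem[Mc]{Mc} L. McCulloh, Galois module structure of abelian extensions. J. Reine Angew. Math. 375/376 (1987).

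\bibitem[MW]{MW} B. Mazur, A. Wiles, Class fields of abelian extensions of $\Q$. Invent. Math. 76 (1984).

\bibitem[Na]{Na} S. Nakajima, On Galois module structure of the cohomology groups of an algebraic variety. Invent. Math. 75 (1984).

\bibitem[O]{O} R. Oliver, Whitehead groups of finite groups. Cambridge Univ. Press, 1988.

\bibitem[P1]{P1} G. Pappas, Galois modules and the theorem of the cube. Invent. Math. 133 (1998).

\bibitem[P2]{P2} G. Pappas, Galois modules, ideal class groups and cubic structures. arXiv:math/0306309.

\bibitem[P3]{P3} G. Pappas, Galois module structure of unramified covers. Math. Ann. 341 (2008).

\bibitem[P4]{P4} G. Pappas, Adams operations and Galois structure. Algebra Number Theory 9 (2015); arXiv:1309.1661.

\bibitem[RS]{RS} P. Roberts, V. Srinivas, Modules of finite length and finite projective dimension. Invent. Math. 151 (2003).

\bibitem[Se]{Se} J.-P. Serre, Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$. Symposium internacional de topolog\'\i a algebraica, Mexico, 1958.

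\bibitem[Ta]{Ta} M. J. Taylor, On Fr\"ohlich's conjecture for rings of integers of tame extensions. Invent. Math. 63 (1981).

\bibitem[To]{To} J.-C. Tougeron, Id\'eaux de fonctions diff\'erentiables. Springer, 1972.

\bibitem[W]{W} L. Washington, Introduction to cyclotomic fields, 2nd ed. Springer, 1997.

\bibitem[We]{We} C. Weibel, The $K$-book. Amer. Math. Soc., 2013.

\end{thebibliography}
\end{document}
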